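\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Allen-Cahn on spheres and minimizing cones]{The Allen-Cahn equation on spheres and area-minimizing cones of large density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of $-\e^2\Delta u+W'(u)=0$ on a closed manifold that have least energy among the functions which are odd with respect to a finite group of isometries. We show that these solutions also minimize, with no symmetry constraint, a weighted energy on the half-cylinder over the manifold. On the round sphere this gives an elementary condition on the group under which the cone over the limit-interface is area-minimizing. In particular, for $n$ even and every $d\le n/5$, the least-area hypersurfaces in the non-zero mod $2$ homology class of the lens space $S^{n-1}/(\Z/2d)$ lift to links of area-minimizing cones, with density comparable to $\sqrt d$. It follows that the largest density of an area-minimizing hypercone in $\R^n$ lies between $\frac14\sqrt n$ and $\sqrt{\pi n/2}$. The classical examples all have density at most $6$.
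\end{abstract}

\maketitle

\section{Introduction}

Variational methods for the Allen-Cahn equation
\begin{equation}\label{AC}
-\e\Delta u+W'(u)/\e=0
\end{equation}
on a closed manifold $M$ have become a standard source of minimal hypersurfaces. Here $W$ is an even double-well potential, and solutions are the critical points of
\[
E_\e(u)=\int_M\frac\e2|\nabla u|^2+\frac{W(u)}\e .
\]
Building on \cite{Guaraco}, Gaspar and Guaraco \cite{GG} described the solutions of least positive energy, and used the symmetry $u\mapsto-u$ to construct solutions at infinitely many min-max levels. Dey \cite{Dey} showed that, as $\e\to0$, these levels recover the widths of the area functional.

The limit-interfaces obtained in this way are smooth up to ambient dimension seven. In higher dimensions they may have singularities, which are modelled on minimal cones. In this article we use equation \eqref{AC} on the sphere to construct new area-minimizing cones, and we determine the order of growth, with the dimension, of the largest density that such a cone can have.

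\subsection*{The analogy with minimal cones}
For a set $\Omega\subset S^{n-1}$ of finite perimeter, let $C\Omega=\{ry:r>0,\ y\in\Omega\}$. We say that $C\Omega$ is \emph{minimizing} if $\Per(C\Omega;B_R)\le\Per(E;B_R)$ whenever $E\triangle C\Omega\subset\subset B_R$. Its boundary is then an area-minimizing hypercone, with density
\[
\Theta(C\Omega)=\Per(\Omega)/|S^{n-2}| .
\]
These are the cones that occur at the singular points of area-minimizing boundaries. They play the same role for phase transitions in $\R^n$. Entire minimizers of the Allen-Cahn energy are one-dimensional for $n\le7$ \cite{Savin}; see \cite{CFFFS,LLW,OAI1} for recent advances on stable solutions and on De Giorgi's conjecture. The counterexamples in higher dimensions \cite{dPKW,PW,LWW} are built on singular minimizing cones.

Few such cones are known. There are none for $n\le 7$ by Simons \cite{Simons}, and the first example is due to Bombieri, De Giorgi and Giusti \cite{BDG}. Further examples were found by Lawson \cite{Lawson}, Ferus and Karcher \cite{FK} and Lawlor \cite{Lawlor}. In codimension one, all of these are cones over isoparametric hypersurfaces, and their minimality is checked by explicit barriers or by Lawlor's curvature criterion. By M\"unzner's theorem \cite{Munzner} an isoparametric hypersurface lies in a level set of a polynomial of degree at most $6$. Crofton's formula then shows that these cones, and their products with Euclidean spaces, have density at most $6$ in every dimension.

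Much is known about the \emph{smallest} density of a cone with an isolated singularity, through the work of Ilmanen and White \cite{IW} and the recent solution of the Solomon-Yau conjecture \cite{OAI2}. At the other extreme, comparison with a ball bounds the density by $\sqrt{\pi n/2}$. We are not aware of any earlier sequence of minimizing hypercones with unbounded density. We will show that the elementary upper bound has the correct order.

The passage from phase transitions to hypersurfaces will rest on the following classical result \cite{Modica,Sternberg}. The proof is the same in the presence of a metric and a weight; compare \cite{Bouchitte}. For a set $E$ we write $u_E={\bf 1}_E-{\bf 1}_{E^c}$.

\subsection*{Theorem A}
{\it Let $N$ be a compact Riemannian manifold, possibly with boundary, and let $\rho>0$ be smooth on $N$. For $v\in H^1(N)$ with $|v|\le1$ put $F_\e(v)=\int_N\rho\,\big(\frac\e2|\nabla v|^2+\frac1\e W(v)\big)$, and let $\Per_\rho(E)$ be the integral of $\rho$ over the reduced boundary of $E$ in the interior of $N$.
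\begin{enumerate}
\item If $\e_j\to0$ and $F_{\e_j}(v_j)$ is bounded, then along a subsequence $v_j\to u_E$ in $L^1$ for some set $E$, and $2\sigma\Per_\rho(E)\le\liminf F_{\e_j}(v_j)$.
\item For every set $E$ of finite perimeter there are functions $v_\e\to u_E$ in $L^1$ with $F_\e(v_\e)\to2\sigma\Per_\rho(E)$.
\end{enumerate}}

\subsection*{List of results and organization}
Let $\Gamma$ be a finite group of isometries of $M$ and let $\chi:\Gamma\to\{\pm1\}$ be a surjective homomorphism. A function $w$ on $M$, possibly vector valued, is \emph{odd} if $w(\gamma x)=\chi(\gamma)w(x)$ for all $\gamma\in\Gamma$. A set $\Omega$ is odd if $u_\Omega$ is odd almost everywhere. A \emph{ground state} is a minimizer of $E_\e$ among odd functions; it is a solution of \eqref{AC}. Our only assumption on the action is the following, where $k>0$.

\medskip
\begin{itemize}
\item[(H$_k$)] For some $q$ there is a smooth odd map $\Psi:M\to\R^q$ with $|\Psi|=1$ and $|\nabla\Psi|^2=\sum_i|\nabla\Psi_i|^2\le k^2$ everywhere.
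\end{itemize}
\medskip

Ground states are in general unstable under variations that are not odd. In Section \ref{sec:ground} we show that this instability disappears on a weighted cylinder, even for large variations (see Theorem \ref{thm:cyl}).

\subsection*{Theorem 1}
{\it Assume {\rm(H$_k$)} and let $u$ be a ground state. Then
\[
\int_0^\infty e^{-t}\Big(E_\e(v(\cdot,t))+2\e k^2\int_M|\partial_tv|^2\Big)dt\ \ge\ E_\e(u)
\]
for every $v\in H^1_{\rm loc}(M\times[0,\infty))$ with $v(\cdot,0)=u$.}

\medskip
When $M=S^{n-1}$, the half-cylinder is the punctured unit ball in logarithmic coordinates. Letting $\e\to0$ in Section \ref{sec:comp}, we obtain a criterion for minimality which requires no knowledge of the link.

\subsection*{Theorem 2}
{\it Let $\Gamma\subset O(n)$ and assume that its action on $S^{n-1}$ satisfies {\rm(H$_k$)} with $2k\le n-1$. If $\Omega\subset S^{n-1}$ has least perimeter among odd sets, then $C\Omega$ is minimizing. Such sets exist, and every limit of ground states as $\e\to0$ is of the form $u_\Omega$ for one of them.}

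\medskip
Sections \ref{sec:upper} and \ref{sec:lower} contain upper and lower bounds for the density. In Section \ref{sec:lens} we apply them to the group generated by $z\mapsto e^{i\pi/d}z$ on $\C^{n/2}$.

\subsection*{Theorem 3}
{\it Let $n$ be even and let $d$ be an integer with $1\le d\le n/5$. There is a minimizing cone $C\Omega\subset\C^{n/2}=\R^n$ which is mapped onto its complement by multiplication by $e^{i\pi/d}$, and whose density satisfies
\[
\tfrac7{10}\sqrt d\ \le\ \Theta(C\Omega)\ \le\ \tfrac{\sqrt5}2\sqrt d .
\]}

\subsection*{Corollary 4}
{\it Let $\Theta_n$ be the supremum of the densities of minimizing cones in $\R^n$. For every $n\ge2$,
\[
\tfrac14\sqrt n\ \le\ \Theta_n\ \le\ \sqrt{\pi n/2}.
\]}

For $d\ge74$ the cones of Theorem 3 have density larger than $6$. They are therefore neither isoparametric nor products of an isoparametric cone with a Euclidean space. By Z. Wang's extension \cite{Wang} of the theorem of Hardt and Simon \cite{HS}, each of them is also the asymptotic cone of a smooth complete area-minimizing hypersurface.

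\subsection*{Remark 1}
The proof of Theorem 1 evaluates a competitor along the graph of a Gaussian random function and averages the resulting energies. For infinitesimal variations this is the familiar localization of a quadratic form by a partition of unity, followed by the Hardy inequality that underlies Simons' stability criterion \cite{Simons}. The point is that both steps have exact nonlinear versions, with the same constants. The addition of a Gaussian variable is suggested by Bobkov's form of the Gaussian isoperimetric inequality \cite{Bobkov}, and averaging was used in a different way by Coron and Gulliver \cite{CG} to prove the minimality of homogeneous harmonic maps. The lower bound for the density adapts an argument of Ledoux \cite{Ledoux}.

\subsection*{Remark 2}
Our construction is not explicit. The cones are smooth outside a closed set of dimension at most $n-8$ \cite{Giusti}, but we do not prove that their links are smooth. We do not determine whether $\Theta_n/\sqrt n$ converges. Finally, on $S^{n-1}$ with $2k\le n-1$, Theorem 1 says that the $0$-homogeneous extension of a ground state minimizes the scale-invariant energy $\int\frac{\e|x|}2|\nabla v|^2+\frac{W(v)}{\e|x|}$ in $\R^n$. We do not construct entire minimizers of the usual Allen-Cahn energy asymptotic to these cones.

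\subsection*{Notation}
As in \cite{GG}, the potential $W\ge0$ is smooth and even, and its only critical points are a maximum at $0$ and two non-degenerate zeros at $\pm1$. We also use the following.

\medskip
\begin{tabular}{lll}
$\sigma$ && the constant $\int_{-1}^1\sqrt{W(s)/2}\,ds$\\
$\varphi$ && the standard Gaussian density on $\R$\\
$|S^j|$ && the volume of the unit $j$-sphere\\
$\Gamma_0$ && the kernel of $\chi$\\
$\gamma_1$ && a fixed element of $\Gamma$ with $\chi(\gamma_1)=-1$\\
$P$ && the infimum of the perimeters of odd subsets of $M$
\end{tabular}

\section{Ground states of $E_\e$}\label{sec:ground}

Throughout Sections \ref{sec:ground}--\ref{sec:upper} we assume (H$_k$). In order to reach every odd set of least perimeter in the limit, we allow a penalization in the energy, in the spirit of \cite{KS}. Fix $\e>0$, $\eta\ge0$ and an odd set $\Omega$, and define
\[
J(w)=E_\e(w)+\eta\int_M(w-u_\Omega)^2 .
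\]
This functional is invariant under $w\mapsto\chi(\gamma)\,w\circ\gamma$, and it does not increase when $w$ is truncated at $\pm1$. By the direct method it attains its minimum $m$ among odd functions in $H^1(M)$, and minimizers satisfy $|u|\le1$. Theorem 1 is the case $\eta=0$ of the following result.

\begin{theorem}\label{thm:cyl}
Let $u$ be an odd function with $J(u)=m$. For every $v\in H^1_{\rm loc}(M\times[0,\infty))$ with $v(\cdot,0)=u$,
\begin{equation}\label{eq:cyl}
\int_0^\infty e^{-t}\Big(J(v(\cdot,t))+2\e k^2\int_M|\partial_tv|^2\Big)dt\ \ge\ m .
\end{equation}
\end{theorem}

The key ingredient is a comparison with functions of one more variable.

\begin{lemma}\label{lem:slice}
Let $U:M\times\R\to[-1,1]$ satisfy
\begin{equation}\label{eq:equiv}
U(\gamma x,\chi(\gamma)z)=\chi(\gamma)U(x,z)\quad\text{for all }\gamma\in\Gamma .
\end{equation}
Assume either that $U$ is smooth with bounded first derivatives, or that $U\in H^1_{\rm loc}$ and $\partial_zU=0$ for $|z|$ large. Then
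\begin{equation}\label{eq:slice}
m\ \le\ \int_\R\Big(J(U(\cdot,z))+\frac{\e k^2}2\int_M|\partial_zU|^2\Big)\varphi(z)\,dz .
\end{equation}
\end{lemma}

We first deduce the theorem, and prove the lemma at the end of the section.

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
We divide the argument into three steps.

\medskip
\noindent{\bf Step 1.} \emph{We may assume that $|v|\le1$, that $v$ is $\Gamma_0$-invariant, and that $\partial_tv=0$ for $t$ large.}

\medskip
We may suppose that the left side of \eqref{eq:cyl} is finite. Truncation at $\pm1$ does not increase it. Since $u$ and $u_\Omega$ are $\Gamma_0$-invariant, Lemma \ref{lem:sort} allows us to replace $v$ by a $\Gamma_0$-invariant function with the same trace, again without increasing it. Next, there are $T_j\to\infty$ with $v(\cdot,T_j)\in H^1(M)$ and $e^{-T_j}J(v(\cdot,T_j))\to0$. Replacing $v(x,t)$ by $v(x,\min\{t,T_j\})$ increases the left side of \eqref{eq:cyl} by at most $e^{-T_j}J(v(\cdot,T_j))$. Hence it suffices to treat these functions.

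\medskip
\noindent{\bf Step 2.} \emph{A family of inequalities.}

\medskip
For $a>0$ and $z\ge0$ define
\[
V_a(x,z)=\begin{cases}u(x)&\text{if }z\le a,\\ v\big(x,2\log(z/a)\big)&\text{if }z\ge a.\end{cases}
\]
Let $U(x,z)=V_a(x,z)$ for $z\ge0$, and $U(x,z)=-V_a(\gamma_1x,-z)$ for $z\le0$. Since $u$ is odd, $U(\cdot,z)=u$ for $|z|\le a$, so $U\in H^1_{\rm loc}$. Since $V_a$ is invariant under the index two subgroup $\Gamma_0$, the function $U$ satisfies \eqref{eq:equiv}. The integrand of \eqref{eq:slice} is even in $z$. Write
\[
e(t)=J(v(\cdot,t))-m,\qquad \kappa(t)=\int_M|\partial_tv(\cdot,t)|^2 .
\]
Subtract $m$ from both sides of \eqref{eq:slice}. The interval $|z|\le a$ contributes nothing, because $J(u)=m$. On $z\ge a$ we substitute $z=ae^{t/2}$, so that $dz=\frac z2\,dt$ and $\partial_zU=\frac2z\,\partial_tv$. We obtain
\begin{equation}\label{eq:a}
0\ \le\ \int_0^\infty\Big(e(t)+\frac{2\e k^2}{z^2}\,\kappa(t)\Big)\frac z2\,\varphi(z)\,dt,\qquad z=ae^{t/2}.
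\end{equation}

\medskip
\noindent{\bf Step 3.} \emph{Integration in $a$.}

\medskip
Multiply \eqref{eq:a} by $a$ and integrate over $a\in(0,\infty)$. For fixed $t$ we have $a\,da=e^{-t}z\,dz$. The order of integration can be exchanged, since $e+m\ge0$, $\kappa\ge0$, and the constant $m$ has a finite double integral. Using $\int_0^\infty\varphi=\int_0^\infty z^2\varphi=\frac12$, we get
\begin{align*}
0&\le\int_0^\infty e^{-t}\int_0^\infty\Big(\frac{z^2}2\,e(t)+\e k^2\kappa(t)\Big)\varphi(z)\,dz\,dt\\
&=\frac14\int_0^\infty e^{-t}\big(e(t)+2\e k^2\kappa(t)\big)\,dt .
\end{align*}
This is \eqref{eq:cyl}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slice}]
Suppose first that $U$ is smooth with bounded first derivatives. Let $\xi$ be a standard Gaussian vector in $\R^q$ and put
\[
f(x)=\langle\xi,\Psi(x)\rangle,\qquad w(x)=U(x,f(x)).
\]
The function $f$ is odd, so $w$ is odd by \eqref{eq:equiv}. Hence $J(w)\ge m$ for every $\xi$.

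Fix $x\in M$. The pair $(f(x),\nabla f(x))$ is a centered Gaussian vector with
\[
\E f(x)^2=1,\qquad \E\,f(x)\nabla f(x)=\tfrac12\nabla|\Psi|^2=0,\qquad \E|\nabla f(x)|^2=|\nabla\Psi|^2\le k^2 .
\]
In particular $f(x)$ has density $\varphi$ and is independent of $\nabla f(x)$. In the square of $\nabla w=\nabla_xU+\partial_zU\,\nabla f$ the cross term therefore has mean zero, and
\[
\E|\nabla w(x)|^2\le\int_\R\big(|\nabla_xU(x,z)|^2+k^2|\partial_zU(x,z)|^2\big)\varphi(z)\,dz .
\]
The expectation of the remaining terms of $J$ at $x$ is their integral against $\varphi(z)\,dz$. Integrating over $M$, we see that $\E J(w)$ is at most the right side of \eqref{eq:slice}. This proves the lemma in the first case.

In the second case, regularize $U$ by the heat semigroup of $M$ in $x$, and by an even, non-negative, compactly supported mollifier in $z$. The resulting functions are smooth, take values in $[-1,1]$ and satisfy \eqref{eq:equiv}. They have $\partial_z=0$ outside a fixed interval, and they converge to $U$ in $H^1(M\times(-R,R))$ for every $R$. Thus \eqref{eq:slice} passes to the limit.
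\end{proof}

\section{Comparison with the area functional}\label{sec:comp}

In this section we let $\e\to0$ in Theorem \ref{thm:cyl}. Note first that $P$ is finite. Indeed, for almost every $\xi$ the function $\langle\xi,\Psi\rangle$ has $0$ as a regular value, and then $\{\langle\xi,\Psi\rangle>0\}$ is a smooth odd set. By compactness and lower semicontinuity of the perimeter, $P$ is attained.

Given $c,T>0$ and a set of finite perimeter $E\subset M\times(0,T)$, with unit normal $(\nu_x,\nu_t)$ in the product metric, define
\[
A_c(E)=\int_{\partial^*E}e^{-t}\sqrt{|\nu_x|^2+c^2\nu_t^2}\, .
\]
If $g$ is the metric of $M$, this is $\Per_\rho(E)$ for the metric $g+c^{-2}dt^2$ and the weight $\rho=ce^{-t}$.

\begin{theorem}\label{thm:limit}
\
\begin{enumerate}
\item If $u_\e$ are ground states, then $E_\e(u_\e)\to2\sigma P$ as $\e\to0$. Every sequence $u_{\e_j}$ with $\e_j\to0$ has a subsequence converging in $L^1$ to $u_\Omega$, where $\Omega$ is odd and $\Per(\Omega)=P$.
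\item Let $\Omega$ be any odd set with $\Per(\Omega)=P$, and let $c\ge2k$. If $E\subset M\times(0,T)$ has finite perimeter and agrees with $\Omega\times(0,T)$ near $t=0$ and near $t=T$, then $A_c(E)\ge(1-e^{-T})P$.
\end{enumerate}
\end{theorem}

Let us see how this implies Theorem 2.

\begin{proof}[Proof of Theorem 2]
The last sentence of the statement follows from Theorem \ref{thm:limit} (1). By scaling, it remains to show that $\Per(E;B_1)\ge\Per(C\Omega;B_1)$ whenever $E\triangle C\Omega\subset\subset B_1$. For $0<s<1$, replacing $E$ by $C\Omega$ inside $B_s$ increases the perimeter by at most $O(s^{n-1})$. We may therefore assume that $E=C\Omega$ in a neighborhood of the origin.

Use the coordinates $x=ry$, with $y\in S^{n-1}$ and $r=e^{-t/(n-1)}$. Then $e^{-t}|dt|=(n-1)r^{n-2}|dr|$ and $(n-1)\partial_t=-r\partial_r$. For a function $v$ this gives
\[
e^{-t}\sqrt{|\nabla_yv|^2+(n-1)^2|\partial_tv|^2}\;dy\,dt=(n-1)\,|\nabla v|\,dx ,
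\]
and the same identity holds for the total variation measures of a $BV$ function. Choose $T$ so large that $E=C\Omega$ near $\overline B_s$, where $s=e^{-T/(n-1)}$. Let $\tilde E\subset S^{n-1}\times(0,T)$ correspond to $E\cap(B_1\setminus\overline B_s)$. Since $n-1\ge2k$, Theorem \ref{thm:limit} (2) yields
\[
\Per(E;B_1\setminus\overline B_s)=\frac{A_{n-1}(\tilde E)}{n-1}\ge\frac{(1-s^{n-1})P}{n-1}=\Per(C\Omega;B_1\setminus\overline B_s).
\]
The two sets agree near $\overline B_s$, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Fix an odd set $\Omega$ with $\Per(\Omega)=P$ and a number $\eta\ge0$. Write $J_\e$ and $m_\e$ for the corresponding objects of Section \ref{sec:ground}, and let $u_\e$ be an odd minimizer of $J_\e$. All functions below take values in $[-1,1]$, so convergence in $L^1$ and in $L^2$ are equivalent. The constants $C$ do not depend on $\e$.

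\medskip
\noindent{\bf Step 1.} \emph{We have $\limsup_{\e\to0}m_\e\le2\sigma P$.}

\medskip
By Theorem A (2) there are $w_\e\to u_\Omega$ with $J_\e(w_\e)\to2\sigma P$. By Lemma \ref{lem:sort} we can replace them by $\Gamma_0$-invariant functions, still called $w_\e$, with $w_\e\to u_\Omega$ and $\limsup J_\e(w_\e)\le2\sigma P$. The functions $\tilde w_\e=-w_\e\circ\gamma_1$ have the same energy and the same limit. Hence $\beta_\e=\int_M(w_\e-\tilde w_\e)^2\to0$.

Let $\theta(s)$ equal $0$ for $s\le-1$, $(1+s)/2$ for $|s|\le1$, and $1$ for $s\ge1$. Then $\theta(s)+\theta(-s)=1$, and
\[
U(x,z)=\theta(z/\e)\,w_\e(x)+\theta(-z/\e)\,\tilde w_\e(x)
\]
satisfies \eqref{eq:equiv}. For $|z|>\e$ the expression in parentheses in \eqref{eq:slice} equals $J_\e(w_\e)$. For $|z|<\e$ it is at most $C(1+\beta_\e/\e)$, by Lemma \ref{lem:interp}. Lemma \ref{lem:slice} then gives
\[
m_\e\le J_\e(w_\e)+C(\e+\beta_\e).
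\]

\medskip
\noindent{\bf Step 2.} \emph{We have $m_\e\to2\sigma P$. If $\eta>0$, then $u_\e\to u_\Omega$.}

\medskip
By Step 1 and Theorem A (1), every sequence $u_{\e_j}$ with $\e_j\to0$ has a subsequence converging to some $u_{\Omega'}$. The set $\Omega'$ is odd, and along this subsequence
\[
2\sigma P\le2\sigma\Per(\Omega')+\eta\int_M(u_{\Omega'}-u_\Omega)^2\le\liminf m_{\e_j}\le\limsup m_{\e_j}\le2\sigma P .
\]
Thus equality holds throughout, which proves the claim. The case $\eta=0$ is item (1) of the theorem.

\medskip
\noindent{\bf Step 3.} \emph{Proof of item (2).}

\medskip
Let $\eta>0$, and regard $u_\e$ as a function on $M\times[0,\infty)$ that does not depend on $t$. For an interval $I$ put
\[
F_\e(v;I)=\int_I\int_Me^{-t}\Big(\frac\e2\big(|\nabla_xv|^2+c^2|\partial_tv|^2\big)+\frac{W(v)}\e\Big).
\]
By Theorem A (2) there are $v_\e\to u_E$ on $M\times(0,T)$ with $F_\e(v_\e;(0,T))\to2\sigma A_c(E)$. Let $\delta\in(0,T/2)$ be so small that $E$ agrees with $\Omega\times(0,T)$ for $t<\delta$ and for $t>T-\delta$. By Step 2, $v_\e-u_\e\to0$ in $L^2$ on these two regions.

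We glue $v_\e$ to $u_\e$ by the usual choice of a good layer. Define
\[
\Lambda(I)=F_\e(v_\e;I)+F_\e(u_\e;I)+\frac1\e\int_I\int_M(v_\e-u_\e)^2 .
\]
Then $\Lambda((0,\delta))=o(1/\e)$, while $(0,\delta)$ contains $\lfloor\delta/\e\rfloor$ disjoint intervals of length $\e$. One of them, $I_\e$, must satisfy $\Lambda(I_\e)=o(1)$. Choose $I_\e'\subset(T-\delta,T)$ in the same way. Let $\hat v_\e$ equal $v_\e$ between these two intervals, and $u_\e$ before $I_\e$ and after $I'_\e$. On the two intervals let it be the convex combination of $u_\e$ and $v_\e$, with coefficients affine in $t$, that joins these values. By Lemma \ref{lem:interp},
\[
F_\e(\hat v_\e;I_\e)+F_\e(\hat v_\e;I'_\e)\le C\big(\Lambda(I_\e)+\Lambda(I_\e')\big)=o(1).
\]
Consequently
\[
F_\e(\hat v_\e;(0,T))\le F_\e(v_\e;(0,T))+2\delta\,m_\e+o(1).
\]

Now apply Theorem \ref{thm:cyl} to $\hat v_\e$. We have $2\e k^2\le\e c^2/2$, the penalization is at most $4\eta\Vol(M)$ on each slice, and $\hat v_\e=u_\e$ for $t\ge T$. Therefore
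\[
m_\e\le F_\e(\hat v_\e;(0,T))+4\eta\Vol(M)+e^{-T}m_\e .
\]
Letting $\e\to0$ we find
\[
2\sigma(1-e^{-T})P\le2\sigma A_c(E)+4\sigma\delta P+4\eta\Vol(M).
\]
Since $\delta$ and $\eta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\section{Upper bound}\label{sec:upper}

We will use a formula for the ratio of the volumes of consecutive spheres. If $X$ is a standard Gaussian vector in $\R^n$, $n\ge2$, then integration in polar coordinates gives
\begin{equation}\label{eq:ratio}
\frac{|S^{n-1}|}{|S^{n-2}|}=\sqrt{2\pi}\;\E|X|^{-1},\qquad (n-1)\,\E|X|^{-1}=\E|X|\le\sqrt n .
\end{equation}
For $n\ge3$ we also have $\E|X|^{-2}=1/(n-2)$.

\begin{theorem}\label{thm:upper}
Under {\rm(H$_k$)} we have $P\le k\Vol(M)/\sqrt{2\pi}$. In particular, if $M=S^{n-1}$ with $n\ge3$ and $\Omega$ is an odd set of least perimeter, then $\Theta(C\Omega)\le k/\sqrt{n-2}$.
\end{theorem}

\begin{proof}
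Let $\psi:\R\to(-1,1)$ be the solution of $\psi'=\sqrt{2W(\psi)}$ with $\psi(0)=0$. It satisfies $\psi(-s)=-\psi(s)$ and $\int_\R\frac12\psi'^2+W(\psi)=2\sigma$. Apply Lemma \ref{lem:slice}, with $\eta=0$, to $U(x,z)=\psi(z/(\e k))$. After the substitution $z=\e ks$ we see that a ground state $u_\e$ satisfies
\[
E_\e(u_\e)\le k\Vol(M)\int_\R\Big(\frac{\psi'(s)^2}2+W(\psi(s))\Big)\varphi(\e ks)\,ds\le\frac{2\sigma k\Vol(M)}{\sqrt{2\pi}} .
\]
The first claim follows from Theorem \ref{thm:limit} (1). On the sphere, \eqref{eq:ratio} and the Cauchy-Schwarz inequality give $\Theta(C\Omega)\le k\,\E|X|^{-1}\le k/\sqrt{n-2}$.
\end{proof}

\section{Lower bound}\label{sec:lower}

The main result of this section does not involve minimality.

\begin{theorem}\label{thm:lower}
Let $n$ be even, let $d\ge1$ be an integer, and let $\Omega\subset S^{n-1}\subset\C^{n/2}$ be a set of finite perimeter with $u_\Omega(e^{i\pi/d}z)=-u_\Omega(z)$ almost everywhere. Then $\Theta(C\Omega)\ge\frac7{10}\sqrt d$.
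\end{theorem}

Let $X,Y$ be independent standard Gaussian vectors in $\R^n$ and put $X_\tau=\cos\tau\,X+\sin\tau\,Y$. We extend functions on the sphere to be $0$-homogeneous on $\R^n\setminus\{0\}$. The following is a spherical form of an inequality of Ledoux \cite{Ledoux}.

\begin{lemma}\label{lem:ledoux}
For every set $\Omega\subset S^{n-1}$ of finite perimeter and every $\tau>0$,
\[
1-\E\big[u_\Omega(X)\,u_\Omega(X_\tau)\big]\le\frac{2\tau}\pi\,\Theta(C\Omega).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Write $u=u_\Omega$. Under $z\mapsto e^{i\pi/d}z$, a monomial $z^\alpha\bar z^\beta$ is multiplied by $e^{i\pi(|\alpha|-|\beta|)/d}$. This factor is different from $-1$ when $|\alpha|+|\beta|<d$. Since the Gaussian measure is invariant under rotations, $u$ is orthogonal to all polynomials of degree less than $d$. Its Hermite expansion is thus $u=\sum_{j\ge d}u_j$, with $\sum_j\|u_j\|^2=1$. For $0<\tau<\pi/2$, Mehler's formula gives
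\[
\E\big[u(X)u(X_\tau)\big]=\sum_{j\ge d}(\cos\tau)^j\|u_j\|^2\le(\cos\tau)^d\le e^{-d\tau^2/2}.
\]
Take $\tau=3/(2\sqrt d)$, which is less than $\pi/2$. By Lemma \ref{lem:ledoux},
\[
\Theta(C\Omega)\ge\frac\pi3\big(1-e^{-9/8}\big)\sqrt d>\frac7{10}\sqrt d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ledoux}]
Let $h$ be smooth on $S^{n-1}$. Almost surely the curve $s\mapsto X_s$ avoids the origin. For each $s$, the position $X_s$ and the velocity $\dot X_s=-\sin s\,X+\cos s\,Y$ are independent standard Gaussian vectors. Hence
\[
\E|h(X_\tau)-h(X)|\le\int_0^\tau\E\big|\langle\nabla h(X_s),\dot X_s\rangle\big|\,ds=\tau\sqrt{2/\pi}\;\E|\nabla h(X)| .
\]
By homogeneity and \eqref{eq:ratio},
\[
\E|\nabla h(X)|=\frac{\E|X|^{-1}}{|S^{n-1}|}\int_{S^{n-1}}|\nabla h|=\frac1{\sqrt{2\pi}\,|S^{n-2}|}\int_{S^{n-1}}|\nabla h| .
\]
Now choose smooth functions $h_j\to u_\Omega$ in $L^1$ with $\int|\nabla h_j|\to2\Per(\Omega)$. In the limit,
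\[
\E|u_\Omega(X_\tau)-u_\Omega(X)|\le\frac{2\tau}\pi\,\frac{\Per(\Omega)}{|S^{n-2}|}.
\]
The lemma follows, because $|a-b|=1-ab$ for $a,b\in\{\pm1\}$.
\end{proof}

\section{Minimizing cones from lens spaces}\label{sec:lens}

We can now combine the previous sections.

\begin{proof}[Proof of Theorem 3]
Let $\Gamma$ be the cyclic group of order $2d$ generated by multiplication by $\zeta=e^{i\pi/d}$ on $\C^{n/2}$, and let $\chi(\zeta)=-1$. Define
\[
\Psi:S^{n-1}\to(\C^{n/2})^{\otimes d},\qquad\Psi(z)=z\otimes\dots\otimes z ,
\]
and regard the target as a real Euclidean space. Then $|\Psi|=1$ and $\Psi(\zeta z)=-\Psi(z)$. The components of $\Psi$ are the real and imaginary parts of holomorphic monomials of degree $d$. They are therefore spherical harmonics, and $-\Delta\Psi=d(d+n-2)\Psi$. From $\Delta|\Psi|^2=0$ we get
\[
|\nabla\Psi|^2=-\langle\Psi,\Delta\Psi\rangle=d(d+n-2).
\]
Thus (H$_k$) holds with $k^2=d(d+n-2)$. Since $d\le n/5$,
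\[
(n-1)^2-4k^2\ge(n-1)^2-\frac{4n}5\Big(\frac{6n}5-2\Big)=\Big(\frac n5-1\Big)^2\ge0 .
\]
By Theorem 2, the cone over an odd set $\Omega$ of least perimeter is minimizing. The lower bound for its density is Theorem \ref{thm:lower}. For the upper bound, note that $n-2\ge4d$. This is clear for $d\ge2$, and for $d=1$ it holds because $n$ is even. Theorem \ref{thm:upper} then gives
\[
\Theta(C\Omega)^2\le d\Big(1+\frac d{n-2}\Big)\le\frac54\,d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary 4]
For $n\le16$ a half-space gives the lower bound. For $n\ge17$, let $n'$ be the even number in $\{n-1,n\}$ and put $d=\lfloor n'/5\rfloor\ge(n-5)/5$. Take the cone in $\R^{n'}$ given by Theorem 3. If $n'=n-1$, take its product with $\R$, which is minimizing and has the same density. Then
\[
\Theta_n^2\ge\frac{49}{100}\cdot\frac{n-5}5\ge\frac n{16}.
\]

The upper bound is the classical comparison with a ball, which we include for completeness. If $C\Omega$ is minimizing, the competitors $C\Omega\setminus B_1$ and $C\Omega\cup B_1$ show that
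\[
\frac{\Per(\Omega)}{n-1}=\Per(C\Omega;B_1)\le\min\big\{\Vol(\Omega),\Vol(S^{n-1}\setminus\Omega)\big\}\le\frac{|S^{n-1}|}2 .
\]
By \eqref{eq:ratio} we conclude that $\Theta(C\Omega)\le\sqrt{\pi/2}\;\E|X|\le\sqrt{\pi n/2}$.
\end{proof}

\begin{remark}
The group $\Gamma$ above acts freely. The boundaries of odd sets are the lifts of the mod $2$ cycles in the non-zero class of $H_{n-2}(L;\Z/2)$, where $L=S^{n-1}/\Gamma$ is the lens space. The proof of Theorem 3 therefore shows that, when $d\le n/5$, \emph{every} mass-minimizing cycle in this class lifts to the link of an area-minimizing cone.
\end{remark}

\begin{remark}
The range of $d$ in Theorem 3 is optimal up to a constant factor. By Theorem \ref{thm:lower} and Corollary 4, no minimizing cone in $\C^{n/2}$ is mapped onto its complement by $e^{i\pi/d}$ when $d\ge4n$. At the other end, a half-space does not have this symmetry for $d\ge2$. The case $d=2$ thus produces a singular minimizing cone in $\R^{10}$, two dimensions above the optimal one \cite{Simons,BDG}.
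\end{remark}

\appendix
\section{Technical Lemmas}

\begin{lemma}\label{lem:sort}
Let a finite group $G$ act by isometries on a Riemannian manifold $N$, possibly with boundary. Let $\mathcal F(v)=\int_NL(y,v,\nabla v)$, with $L\ge0$, satisfy $\mathcal F(v\circ\gamma)=\mathcal F(v)$ for all $v$ and all $\gamma\in G$. For every $v\in H^1_{\rm loc}(N)$ there is a $G$-invariant $v'\in H^1_{\rm loc}(N)$ with
\[
\mathcal F(v')\le\mathcal F(v)\qquad\text{and}\qquad\min_{\gamma\in G}v\circ\gamma\le v'\le\max_{\gamma\in G}v\circ\gamma .
\]
In particular, if $v$ has a $G$-invariant trace, then $v'$ has the same trace. If $N$ is compact and $v_j\to h$ in $L^1$ with $h$ invariant, then $v_j'\to h$ in $L^1$.
\end{lemma}

\begin{proof}
For $a,b\in H^1_{\rm loc}$ we have $\nabla a=\nabla b$ almost everywhere on $\{a=b\}$. Hence
\[
\mathcal F(\min\{a,b\})+\mathcal F(\max\{a,b\})=\mathcal F(a)+\mathcal F(b).
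\]
Let $v^{(1)}\le\dots\le v^{(|G|)}$ be the functions obtained by arranging the values $v(\gamma y)$, $\gamma\in G$, in increasing order at each point $y$. They are $G$-invariant. They arise from the list $(v\circ\gamma)_{\gamma\in G}$ by a fixed finite sequence of replacements of a pair by its minimum and its maximum. So they belong to $H^1_{\rm loc}$, and $\sum_i\mathcal F(v^{(i)})=|G|\,\mathcal F(v)$. Let $v'$ be one of them with the smallest value of $\mathcal F$.
\end{proof}

\begin{lemma}\label{lem:interp}
There is $C=C(W)$ such that
\[
W\big(\theta a+(1-\theta)b\big)\le C\big(W(a)+|a-b|^2\big)
\]
for all $a,b\in[-1,1]$ and $\theta\in[0,1]$.
\end{lemma}

\begin{proof}
The zeros of $W$ are non-degenerate minima, so $\sqrt W$ is Lipschitz on $[-1,1]$. Thus $\sqrt W(\theta a+(1-\theta)b)\le\sqrt{W}(a)+C|a-b|$, and it suffices to square this inequality.
\end{proof}

\end{document}
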